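\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\La}{\Lambda}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ol}{\overline}
\newcommand{\bsm}{\left(\begin{smallmatrix}}
\newcommand{\esm}{\end{smallmatrix}\right)}

\title{Unknotting orientable surfaces in simply-connected $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a locally flat orientable surface with knot group~$\Z$ in a closed simply-connected $4$-manifold~$X$ is forced to be unknotted: this happens exactly when the genus is positive, or~$X$ is indefinite, or~$b_2(X)\leq 1$.
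For an arbitrary knot~$K$, we show that surfaces in a punctured~$X$ with knot group~$\Z$ and boundary~$K$ are unique up to isotopy rel.\ boundary in every genus above the minimal one.
These results extend theorems of Conway about~$S^4$ and about Alexander polynomial one knots in~$\partial D^4$.
The main step is a cancellation theorem for hermitian forms over~$\Z[t^{\pm1}]$ that requires only Witt index one.
\end{abstract}

\maketitle

\section{Introduction}

A locally flat, compact, connected, oriented surface in a simply-connected $4$-manifold is a \emph{$\Z$-surface} if its complement has fundamental group~$\Z$.
The simplest closed examples are the \emph{unknotted} surfaces, i.e.\ those that are isotopic to a standard surface in a $4$-ball, and one would like to know whether there are any others.
Throughout, $X$ is a closed simply-connected topological $4$-manifold, $N$ is a compact simply-connected topological $4$-manifold with boundary~$S^3$, and isotopies are topological and ambient.

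For~$X=S^4$, every $\Z$-surface is unknotted.
This is due to Freedman and Quinn in genus~$0$~\cite{FQ}, to Conway and Powell in genus at least~$3$~\cite{CP}, and to Conway in genus~$1$ and~$2$~\cite{Conway}.
For other~$X$, the picture is incomplete.
Building on work of Hambleton and Teichner~\cite{HT}, Sunukjian proved that $\Z$-surfaces are unknotted when~$b_2(X)-|\sigma(X)|\geq 6$~\cite[Theorem~7.2]{Sunukjian}.
On the other hand, the rank~$4$ hermitian forms of~\cite{HT,FHMT} give rise to knotted $\Z$-spheres in~$\#^4\mathbb{CP}^2$.
The general question is~\cite[Problem~1]{CPP}.

\medbreak

Our first result decides the unknotting problem for every~$X$ and in every genus.

\begin{theorem}\label{thm:Closed}
Let~$X$ be a closed simply-connected $4$-manifold and let~$g\geq 0$.
\begin{enumerate}
\item If~$g\geq 1$, or~$X$ is indefinite, or~$b_2(X)\leq 1$, then every genus~$g$ $\Z$-surface in~$X$ is unknotted.
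\item If~$X$ is definite and~$b_2(X)\geq 2$, then~$X$ contains infinitely many $\Z$-spheres, no two of which are related by a homeomorphism of~$X$.
\end{enumerate}
\end{theorem}

Next, consider surfaces with boundary.
If~$K$ has Alexander polynomial one, then $\Z$-surfaces in~$D^4$ with boundary~$K$ are determined by their genus~\cite[Theorem~1.3]{Conway}.
We remove the restrictions on both the knot and the $4$-manifold.
Write~$g_\Z(N,K)$ for the least genus of a $\Z$-surface in~$N$ with boundary~$K$.

\begin{theorem}\label{thm:Boundary}
Let~$K\subset\partial N$ be any knot.
For every~$g>g_\Z(N,K)$, there is exactly one genus~$g$ $\Z$-surface in~$N$ with boundary~$K$, up to isotopy rel.\ boundary.
In particular, two $\Z$-surfaces with the same genus and boundary become isotopic rel.\ boundary once a single trivial tube is added to each.
\end{theorem}

That some number of tubes suffices is known from work of Baykur and Sunukjian~\cite{BS}; see also~\cite[Appendix~A]{CP}.
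The range in Theorem~\ref{thm:Boundary} is optimal: uniqueness can fail in genus~$g_\Z(N,K)$, even for~$N=D^4$; see the discussion after~\cite[Theorem~1.3]{CP}.
Since pushed-in Seifert surfaces are $\Z$-surfaces, Theorem~\ref{thm:Boundary} also shows that a $\Z$-surface in~$D^4$ whose genus exceeds the Seifert genus of its boundary is isotopic to a pushed-in Seifert surface.

The algebra behind Theorem~\ref{thm:Closed} has the following further consequence.

\begin{theorem}\label{thm:Split}
A closed oriented $4$-manifold with fundamental group~$\Z$ that is either indefinite or smooth is homeomorphic to~$X\#(S^1\times S^3)$ for some simply-connected~$X$.
Every closed smooth $\Z$-surface in a smooth~$X$ is topologically unknotted.
\end{theorem}

The first sentence was conjectured in~\cite{HT} and~\cite[Conjecture~1.3]{FHMT}.
It is asserted in papers of Kawauchi~\cite{KawIndef,KawDef}, together with its consequences for spheres, and we do not claim priority for these statements.
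The history of the indefinite case is recounted in~\cite[Section~1.1]{CP}, where an independent account is called for.
Our proofs make no use of~\cite{KawIndef,KawDef}.

\subsection{Proof outline}\label{sub:Outline}
Set~$\La:=\Z[t^{\pm1}]$, with involution~$\ol t=t^{-1}$, and set~$x:=t-1$.
A \emph{form} is a finitely generated free $\La$-module~$M$ with a nondegenerate hermitian pairing~$\lambda$.
Its dual lattice is
\[
M^\#:=\{m\in M\otimes_\La\Q(t): \lambda(m,M)\subset\La\},
\]
and~$M$ is \emph{nonsingular} if~$M^\#=M$.
We attach two invariants to~$M$:
\[
A(M):=x\cdot(M^\#/M),\qquad Q(M):=M/M^\circ,\quad\text{where }M^\circ:=M\cap xM^\#.
\]
The module~$A(M)$ carries the linking form~$\lambda \bmod \La$.
The abelian group~$Q(M)$ carries the symmetric form~$\lambda|_{t=1}$; it is the quotient of~$M/xM$ by its radical.
Both invariants are additive under orthogonal sums.
They vanish on the form~$\HH$ with basis~$e,f$ and
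\[
\lambda(e,e)=\lambda(f,f)=0,\qquad \lambda(e,f)=x.
\]
We say that~$M$ is \emph{admissible} if~$M^\#/M\cong A\oplus(\La/x)^r$ for some~$r$ and some module~$A$ on which~$x$ acts bijectively.
In this case~$A(M)\cong A$.

Theorem~\ref{thm:Boundary} and the positive genus case of Theorem~\ref{thm:Closed} rest on the following classification.

\begin{theorem}\label{thm:Classification}
Let~$M$ and~$M'$ be admissible forms of the same rank, and assume that~$\HH$ is an orthogonal summand of~$M'$.
Then every pair of isometries~$\beta\colon A(M)\to A(M')$ and~$\phi\colon Q(M)\to Q(M')$ is induced by an isometry~$M\to M'$.
\end{theorem}

This in turn follows from our main technical result.

\begin{theorem}\label{thm:Cancellation}
Let~$M$ and~$M'$ be forms, and assume that~$\HH$ is an orthogonal summand of~$M'$.
For every isometry~$\Phi\colon M\oplus\HH^{\oplus n}\to M'\oplus\HH^{\oplus n}$, there is an isometry~$M\to M'$ that induces the same maps as~$\Phi$ on~$A(M)$ and~$Q(M)$.
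\end{theorem}

For forms that are divisible by~$x$, the work of Bass~\cite{Bass} gives cancellation when~$M'$ contains three copies of~$\HH$~\cite[Proposition~7.3]{CP}, and also when it contains two~\cite[Theorem~1.6]{Conway}.
The case~$M'=\HH$ follows from~\cite[Theorem~1.7]{Conway}, which is an ingredient in our proof.

The exterior of a sphere has a nonsingular form, so it has no~$\HH$ summand and a separate statement is needed.
Call a form \emph{extended} if it is isometric to~$Q\otimes\La$ for some symmetric form~$Q$ over~$\Z$.

\begin{theorem}\label{thm:Nonsingular}
Let~$Q$ be a unimodular symmetric form over~$\Z$.
\begin{enumerate}
\item If~$Q$ is indefinite or has rank at most~$1$, then every nonsingular form~$M$ with~$Q(M)\cong Q$ is extended.
\item If~$Q$ is definite of rank at least~$2$, then there are infinitely many nonsingular forms~$M$ with~$Q(M)\cong Q$ that are pairwise non-isometric, even up to the substitution~$t\mapsto t^{-1}$.
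\end{enumerate}
\end{theorem}

To pass from algebra to topology we use four known facts.
Let~$\Sigma$ be a genus~$g$ $\Z$-surface that is either closed in~$Z=X$, or has boundary~$K$ in~$Z=N$.
Write~$M_\Sigma$ for the equivariant intersection form of its exterior, $Q_Z$ for the intersection form of~$Z$, and~$A_K$ for the Alexander module of~$K$, with~$A_K:=0$ in the closed case.
\begin{enumerate}
\item[(T1)] The form~$M_\Sigma$ has rank~$b_2(Z)+2g$, and~$M_\Sigma^\#/M_\Sigma$ is identified with the Alexander module~$A_K\oplus(\La/x)^{2g}$ of the boundary of the exterior.
Thus~$M_\Sigma$ is admissible and~$A(M_\Sigma)=A_K$, with minus the Blanchfield form.
The inclusion of the exterior identifies~$Q(M_\Sigma)$ with~$Q_Z$.
See~\cite[Sections~3 and~5]{CP} and~\cite[Section~1]{CPP}.
\item[(T2)] Adding a trivial tube to~$\Sigma$ gives a $\Z$-surface with form~$M_\Sigma\oplus\HH$. The unknotted surface in~$X$ has form~$(Q_X\otimes\La)\oplus\HH^{\oplus g}$. See~\cite[Section~4 and Lemma~6.1]{CP}.
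\item[(T3)] Suppose that~$\Sigma$ and~$\Sigma'$ have the same genus and boundary.
If an isometry~$M_\Sigma\to M_{\Sigma'}$ induces the identity on~$A_K$ and on~$Q_Z$, then the surfaces are isotopic rel.\ boundary.
Indeed, the isometry is realised by a homeomorphism of pairs that fixes~$\partial Z$~\cite[Theorems~1.3 and~1.4]{CP}.
This homeomorphism acts trivially on~$H_2(Z)$, so it is isotopic to the identity rel.\ boundary~\cite[Theorem~A and Corollary~C]{OP}.
\item[(T4)] Every nonsingular form~$M$ with~$Q(M)\cong Q_X$ is isometric to~$M_S$ for some $\Z$-sphere~$S\subset X$~\cite[Theorem~1.11]{CPP}.
\end{enumerate}

\begin{proof}[Proof of Theorems~\ref{thm:Closed} and~\ref{thm:Boundary} assuming Theorems~\ref{thm:Classification} and~\ref{thm:Nonsingular}]
In the setting of Theorem~\ref{thm:Boundary}, let~$\Sigma'$ be the genus~$g$ surface obtained by adding trivial tubes to a $\Z$-surface of minimal genus.
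In the setting of Theorem~\ref{thm:Closed} with~$g\geq1$, let~$\Sigma'$ be the unknotted surface.
In both cases~$\HH$ is a summand of~$M_{\Sigma'}$ by~(T2).
Given another $\Z$-surface~$\Sigma$ with the same genus and boundary, (T1) allows us to apply Theorem~\ref{thm:Classification} to~$M_\Sigma$ and~$M_{\Sigma'}$, with~$\beta$ and~$\phi$ the identity maps.
By~(T3), $\Sigma$ is isotopic to~$\Sigma'$ rel.\ boundary.

Now let~$S\subset X$ be a $\Z$-sphere.
If~$M_S$ is extended, choose an isometry~$M_S\to Q_X\otimes\La$.
After composing with an automorphism of~$Q_X$, it induces the identity on~$Q_X$, so~$S$ is unknotted by~(T2) and~(T3).
Theorem~\ref{thm:Nonsingular}(1) therefore gives the remaining cases of Theorem~\ref{thm:Closed}(1).

Finally, a homeomorphism of a definite~$X$ with~$b_2(X)>0$ preserves the orientation.
If it carries one $\Z$-sphere to another, their forms are therefore isometric up to~$t\mapsto t^{-1}$.
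Theorem~\ref{thm:Closed}(2) thus follows from Theorem~\ref{thm:Nonsingular}(2) and~(T4).
\end{proof}

\subsection{Outline of the proof of Theorem~\ref{thm:Cancellation}}
As in~\cite{Bass}, the task is to move an isotropic vector~$v\in M_0\oplus\HH\oplus\HH$ to a standard basis vector.
Let~$v'=\sum_i (a_ie_i+b_if_i)$ be the component of~$v$ in~$\HH\oplus\HH$.
The classical method arranges that the~$b_i$ generate the unit ideal.
General position cannot achieve this with only two coordinates, because~$\La$ has Krull dimension~$2$.

Our observation is that it is enough for~$b_1$ and~$b_2$ to generate the unit ideal \emph{modulo~$\lambda(v',v')$}.
Under this condition, Lemma~\ref{lem:Partner} constructs an isotropic~$w\in\HH\oplus\HH$ with~$\lambda(w,v)=x$.
When~$\lambda(v',v')\neq0$, the condition concerns a ring of dimension at most~$1$, so general position does apply (Proposition~\ref{prop:Partner}).
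Conway's rank~$2$ theorem then shows that~$w$ is a standard basis vector up to isometry, after which~$v$ is easily moved.

\subsection*{Organisation}
Section~\ref{sec:Setup} reduces Theorem~\ref{thm:Classification} to Theorem~\ref{thm:Cancellation}, which is proved in Section~\ref{sec:Cancellation}.
Section~\ref{sec:Nonsingular} proves Theorems~\ref{thm:Nonsingular} and~\ref{thm:Split}.
Appendix~\ref{sec:Avoid} contains an elementary prime avoidance lemma.

\subsection*{Conventions}
Hermitian pairings are linear in the first variable, and direct sums of forms are orthogonal.
Finitely generated projective $\La$-modules are free~\cite[Chapter~V, Corollary~4.12]{Lam}, so an orthogonal summand of a form is a form.
Two elements of the unique factorisation domain~$\La$ are \emph{coprime} if they have no common irreducible factor.
The ideal they generate then lies in only finitely many prime ideals, all of which are maximal.

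\section{Set-up and reduction to cancellation}\label{sec:Setup}

This section shows that the invariants~$A$ and~$Q$ classify admissible forms up to adding copies of~$\HH$.

\begin{notation}\label{not:Ring}
Set
\[
u:=x\ol x=-(x+\ol x),\qquad h:=1+t^{-1},\qquad R:=\Z[u].
\]
Note that~$\ol x=-t^{-1}x$ and~$\ol h=th$.
The ring~$R$ is the fixed ring of the involution, and we have~$\La=R\oplus Rh$ and~$R\cap x\La=uR$.
The $R$-linear map
\[
\ell\colon\La\to R,\qquad \ell(c):=-(xc+\ol x\,\ol c)/u
\]
satisfies~$\ell(1)=1$ and~$\ell(h)=0$, so its kernel is~$Rh$.
For vectors~$v,w$ in a form~$M$, set
\[
\mu(v,w):=\lambda(v,w)/x,\qquad q(v):=-\lambda(v,v)/u .
\]
The element~$\mu(v,w)$ lies in~$\La$ as soon as one of~$v,w$ lies in~$M^\circ$.
For~$v,w\in M^\circ$, we have~$q(v)\in R$ and
\begin{equation}\label{eq:Polar}
q(v+w)=q(v)+q(w)+\ell(\mu(v,w)).
\end{equation}
In~$\HH$, we have~$\mu(e,f)=1$, $\mu(f,e)=-t^{-1}$ and~$q(ae+bf)=\ell(a\ol b)$.
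Moreover~$\HH^\circ=\HH$ and~$\HH^\#=x^{-1}\HH$.
\end{notation}

We use the unknotting theorem in~$S^4$ in the following algebraic form.

\begin{theorem}[Conway, Conway--Powell]\label{thm:Base}
A form~$P$ with~$A(P)=0$ and~$Q(P)=0$ is isometric to~$\HH^{\oplus g}$ for some~$g$.
\end{theorem}
\begin{proof}
By~\cite[Theorem~1.2 and Proposition~1.9]{Conway}, a form of rank~$2g$ is isometric to~$\HH^{\oplus g}$ if it vanishes at~$t=1$ and its boundary linking form is isometric to that of~$\HH^{\oplus g}$.
Our hypotheses say that~$P=xP^\#$, so~$P$ has Gram matrix~$xB$ with~$B$ invertible over~$\La$.
The linking form is represented by~$x^{-1}B^{-1}$ on a sum of copies of~$\La/x$, and hence depends only on~$B(1)$.
Since~$xB$ is hermitian, the unimodular matrix~$B(1)$ is skew-symmetric.
It is therefore congruent over~$\Z$ to the standard symplectic matrix of some size~$2g$, which is the matrix that arises from~$\HH^{\oplus g}$.
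\end{proof}

The next proposition is a variant of the classical fact that a lattice is stably determined by its discriminant form; compare~\cite{Durfee}.
For surface exteriors, the existence of a stable isometry is~\cite[Proposition~1.6]{CP}.
Here we also need to prescribe the induced maps.

\begin{proposition}\label{prop:Stable}
Let~$M$ and~$M'$ be admissible forms of rank~$k$.
Every pair of isometries~$\beta\colon A(M)\to A(M')$ and~$\phi\colon Q(M)\to Q(M')$ is induced by an isometry~$M\oplus\HH^{\oplus k}\to M'\oplus\HH^{\oplus k}$.
\end{proposition}
\begin{proof}
Set~$M^+:=M+xM^\#$, so that~$M^+/M=A(M)$.
Admissibility gives~$M^+=M+xM^+$ and an exact sequence
\[
0\to Q(M)\to M^\#/xM^\#\to M^\#/M^+\to0,
\]
whose last term is free abelian.
The sequence splits, so the projection~$M\to Q(M)$ extends to a $\La$-linear map~$\rho\colon M^\#\to Q(M)$.
Choose a basis of~$M^\#$ whose reduction modulo~$x$ is adapted to the splitting.
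Multiplying some of its elements by~$x$ gives a basis~$m_1,\dots,m_k$ of~$M^+$.

We first construct a map that induces~$\beta$ and~$\phi$ but need not preserve the pairings.
Since~$M^\#$ is free, we can lift~$\phi\rho$ to a map~$b'\colon M^\#\to M'$, and we can lift the composite
\[
M^\#\to M^\#/M\to A(M)\xrightarrow{\,x^{-1}\beta\,}A(M')\subset (M')^\#/M'
\]
to a map~$b''\colon M^\#\to(M')^\#$.
Here the second arrow is the projection onto the summand~$A(M)$.
Since~$b''(M)\subset M'$, the map~$b:=b'+xb''$ sends~$M$ into~$M'$ and induces~$\beta$ and~$\phi$.

Next, we correct the defect
\[
\delta(m,n):=\lambda(m,n)-\lambda(bm,bn),\qquad m,n\in M^+.
\]
It takes values in~$\La$ because~$\beta$ is an isometry, and~$\delta(M,M)\subset x\La$ because~$\phi$ is an isometry.
As~$M^+=M+xM^+$, all of its values lie in~$x\La$.
Define~$c\colon M^+\to\HH^{\oplus k}$ by
\[
c(m_i):=e_i-\frac{\delta(m_i,m_i)}{u}f_i+\sum_{j>i}\frac{\delta(m_i,m_j)}{\ol x}f_j.
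\]
Then~$\lambda(cm_i,cm_j)=\delta(m_i,m_j)$ for all~$i,j$, so~$\iota:=(b,c)$ preserves the pairings.
Set~$W:=M'\oplus\HH^{\oplus k}$ and extend~$\iota$ linearly over~$\Q(t)$.
We have~$\iota(M)\subset W$, and~$\iota(M^\#)\subset W^\#$ because~$xM^\#\subset M^+$.
Since~$c(M^+)\subset\HH^{\oplus k}$, the map~$\iota$ still induces~$\beta$ and~$\phi$.

Given~$w\in W$, let~$\iota(m)$ be its orthogonal projection to~$\iota(M\otimes\Q(t))$.
Then~$\lambda(m,M^\#)=\lambda(w,\iota M^\#)\subset\La$, so~$m\in M^{\#\#}=M$.
It follows that~$W=\iota(M)\oplus P$ for a form~$P$ of rank~$2k$.
Since~$\beta$ and~$\phi$ are surjective, $A(P)$ and~$Q(P)$ vanish.
Theorem~\ref{thm:Base} gives~$P\cong\HH^{\oplus k}$, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Classification} assuming Theorem~\ref{thm:Cancellation}]
Apply Theorem~\ref{thm:Cancellation} to the isometry provided by Proposition~\ref{prop:Stable}.
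\end{proof}

\section{Cancellation in Witt index one}\label{sec:Cancellation}

This section proves Theorem~\ref{thm:Cancellation}.
Fix a form~$W=M_0\oplus\HH_1\oplus\HH_2$, where~$\HH_i$ is a copy of~$\HH$ with basis~$e_i,f_i$.
Let~$\Gamma$ be the group of isometries of~$W$ that induce the identity on~$A(W)$ and~$Q(W)$.
It contains the isometries of~$\HH_1\oplus\HH_2$.
We write a vector~$v\in W^\circ$ as
\[
v=z+a_1e_1+b_1f_1+a_2e_2+b_2f_2,\qquad z\in M_0^\circ,
\]
and call it \emph{unimodular} if the ideal~$\mu(v,W^\circ)=\mu(z,M_0^\circ)+(a_1,b_1,a_2,b_2)$ equals~$\La$.
Isometries preserve this property.

\subsection{Elementary isometries}

\begin{construction}\label{cons:Moves}
For~$r\in R$, each of the substitutions
\[
a_i\mapsto a_i+rhb_i \qquad\text{and}\qquad b_i\mapsto b_i+r\ol h a_i
\]
defines an isometry of~$\HH_i$, because~$xh=t-t^{-1}$ changes sign under the involution.
So does the map~$J_i$ with~$J_i(e_i)=f_i$ and~$J_i(f_i)=-t^{-1}e_i$.

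Set~$W_i:=\HH_i^\perp$.
For~$y\in W_i^\circ$, the \emph{Eichler transformation}~$E_i(y)$ is defined by
\begin{equation}\label{eq:Eichler}
v_0+ae_i+bf_i\ \longmapsto\ (v_0+by)+\bigl(a-\mu(v_0,y)-q(y)b\bigr)e_i+bf_i\qquad(v_0\in W_i).
\end{equation}
It fixes~$e_i$, sends~$v_0$ to~$v_0-\mu(v_0,y)e_i$, and sends~$f_i$ to~$y-q(y)e_i+f_i$.
The last two vectors are orthogonal and the last one is isotropic, from which one sees that~$E_i(y)$ is an isometry.
Formula~\eqref{eq:Eichler} shows that~$E_i(y)-1$ maps~$W$ into~$W^\circ$ and~$xW^\#$ into~$W$.
Hence~$E_i(y)\in\Gamma$.
As an example, $E_2(sf_1)$ acts by
\begin{equation}\label{eq:Levi}
b_1\mapsto b_1+sb_2,\qquad a_2\mapsto a_2-\ol s a_1 .
\end{equation}
\end{construction}

\begin{lemma}\label{lem:Clear}
If~$v\in W^\circ$ is isotropic and~$\mu(e_2,v)=1$, then some element of~$\Gamma$ fixes~$e_2$ and sends~$v$ to~$f_2$.
\end{lemma}
\begin{proof}
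We have~$v=v_0+ae_2+f_2$ with~$v_0\in W_2^\circ$.
The isometry~$E_2(-v_0)$ sends~$v$ to a vector of the form~$a'e_2+f_2$.
This vector is isotropic, so~$\ell(a')=0$ and~$a'\in Rh$.
Now apply the substitution~$a_2\mapsto a_2-a'b_2$.
\end{proof}

\subsection{Finding an isotropic partner}
The following lemma is the key step.

\begin{lemma}\label{lem:Partner}
Let~$v=\sum_i(a_ie_i+b_if_i)\in\HH_1\oplus\HH_2$.
If~$(b_1,b_2,\lambda(v,v))=\La$, then there is an isotropic~$w\in\HH_1\oplus\HH_2$ with~$\mu(w,v)=1$.
\end{lemma}
\begin{proof}
Set~$I:=(b_1,b_2)$ and~$S:=a_1\ol b_1+a_2\ol b_2\in\ol I$, so that
\[
\lambda(v,v)=xS+\ol x\,\ol S=-u\,\ell(S).
\]
Conjugating the hypothesis gives~$1=d+s\lambda(v,v)$ for some~$d\in\ol I$ and~$s\in\La$.
We draw two conclusions.
First, $\ol I+(\ol S)=\La$.
Secondly, applying~$\ell$ gives~$1=\ell(d-u\ell(s)S)$, so there is a~$c\in I$ with~$\ell(\ol c)=1$.

Write~$c=b_2\gamma_1-b_1\gamma_2$ with~$\gamma_i\in\La$.
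For~$\alpha_1,\alpha_2,\kappa\in\La$, consider the vectors
\[
w_0:=\sum_i\bigl(\alpha_ie_i+(\gamma_i+\kappa b_i)f_i\bigr),\qquad w_1:=\ol b_2e_1-\ol b_1e_2.
\]
We have
\[
\mu(w_0,v)=\alpha_1\ol b_1+\alpha_2\ol b_2-t^{-1}\kappa\ol S-t^{-1}(\gamma_1\ol a_1+\gamma_2\ol a_2).
\]
Since~$\ol I+(\ol S)=\La$, we can choose~$\alpha_1,\alpha_2,\kappa$ so that~$\mu(w_0,v)=1$.
The vector~$w_1$ is isotropic and orthogonal to~$v$, and regardless of these choices
\[
\mu(w_1,w_0)=\ol{b_2(\gamma_1+\kappa b_1)-b_1(\gamma_2+\kappa b_2)}=\ol c.
\]
Set~$w:=w_0-q(w_0)w_1$.
Then~$\mu(w,v)=1$, and~\eqref{eq:Polar} gives~$q(w)=q(w_0)-q(w_0)\ell(\ol c)=0$.
\end{proof}

\subsection{General position}
We now arrange for the hypothesis of Lemma~\ref{lem:Partner} to hold.
The tool is Lemma~\ref{lem:Avoid}, which allows us to move a coordinate out of finitely many prime ideals at once.

\begin{proposition}\label{prop:Partner}
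If~$v\in W^\circ$ is unimodular, then there are an isometry~$\Psi\in\Gamma$ and an isotropic~$w\in\HH_1\oplus\HH_2$ with~$\mu(w,\Psi v)=1$.
\end{proposition}
\begin{proof}
We apply a sequence of elements of~$\Gamma$, keeping the same names for~$v$ and its coordinates.
Write~$\mathfrak c_i:=\mu(v,W_i^\circ)$ for the ideal determined by the current~$v$.
Unimodularity means that~$\mathfrak c_i+(a_i,b_i)=\La$.
As~$y$ ranges over~$hW_i^\circ$, formula~\eqref{eq:Eichler} shows that~$E_i(y)$ has the following effect:
\begin{itemize}
\item it fixes~$b_i$;
\item modulo~$b_i$, it adds an arbitrary element of~$h\mathfrak c_i$ to~$a_i$;
\item it changes the coordinates in the other copy of~$\HH$ by multiples of~$hb_i$.
\end{itemize}

\smallskip
\emph{Step 1: we arrange that~$b_1\equiv b_2\equiv1 \bmod h$.}
Reduction modulo~$h$ is evaluation at~$t=-1$.
Consider the integer matrix
\[
\begin{pmatrix} b_1&-a_2\\ b_2&a_1\end{pmatrix}\bmod h .
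\]
For~$s\in\Z$, the isometries~$E_2(sf_1)$ and~$E_1(sf_2)$ act on it by the two elementary row operations.
The isometry~$E_2(se_1)$ and its conjugate by~$J_1J_2$ act by the two elementary column operations.
We may thus make the matrix diagonal, so that~$a_2\equiv b_2\equiv0$.
By unimodularity, there is a~$y\in M_0^\circ$ with~$\mu(z,y)\in1+(a_1,b_1,h)$.
After applying~$E_2(y)$, the entries of the matrix have greatest common divisor~$1$.
Further row and column operations then make its first column equal to~$(1,1)^T$.

All later steps preserve these congruences.
In particular, the~$b_i$ are nonzero, and \emph{a prime ideal that contains~$b_1$ or~$b_2$ does not contain~$h$}.

\smallskip
\emph{Step 2: we make~$a_1$ and~$b_1$ coprime.}
No prime ideal containing~$b_1$ contains~$(a_1)+h\mathfrak c_1$.
Apply Lemma~\ref{lem:Avoid}(1) to the irreducible factors of~$b_1$, and use the corresponding~$E_1(y)$ with~$y\in hW_1^\circ$.

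\smallskip
\emph{Step 3: we make~$b_1$ and~$b_2$ coprime.}
No irreducible factor of~$b_2$ divides both~$b_1$ and~$\ol ha_1$.
By Lemma~\ref{lem:Avoid}(2), a substitution~$b_1\mapsto b_1+r\ol ha_1$ achieves the goal.
The ideal~$I:=(b_1,b_2)$ now lies in only finitely many maximal ideals.

\smallskip
\emph{Step 4: we arrange that~$(a_2)+I=\La$.}
The isometries~$E_2(y)$ with~$y\in hW_2^\circ$ do not change~$I$.
No maximal ideal containing~$I$ contains~$(a_2)+h\mathfrak c_2$, so Lemma~\ref{lem:Avoid}(1) provides a suitable~$y$.

\smallskip
Let~$v'$ be the component of~$v$ in~$\HH_1\oplus\HH_2$, and set~$n:=\lambda(v',v')$.
For~$w\in\HH_1\oplus\HH_2$, we have~$\mu(w,v)=\mu(w,v')$.
By Step~4, there is a~$w_0\in\HH_1\oplus\HH_2$ with~$\mu(w_0,v')=1$.
If~$n=0$, then~$w:=w_0-q(w_0)v'$ satisfies~$\mu(w,v')=1$ and is isotropic by~\eqref{eq:Polar}, so we are done.
Assume that~$n\neq0$.
The last two steps use isometries of~$\HH_1\oplus\HH_2$ and so do not change~$n$.

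\smallskip
\emph{Step 5: we make~$b_1$ and~$n$ coprime.}
Use~\eqref{eq:Levi} with~$s\in h\ol I$.
This preserves~$I$, and it preserves~$(a_2)+I$ because~$\ol s\in I$.
It adds an arbitrary element of~$hb_2\ol I$ to~$b_1$.
An irreducible factor of~$b_1$ divides neither~$h$ nor~$b_2$, and it does not divide both of the coprime elements~$\ol b_1,\ol b_2$.
We can therefore apply Lemma~\ref{lem:Avoid}(1) to the irreducible factors of~$n$.

\smallskip
\emph{Step 6: we arrange that~$(b_1,b_2,n)=\La$.}
Only finitely many maximal ideals contain~$(b_1,n)$.
Since~$(a_2,b_1,b_2)=\La$, none of them contains both~$b_2$ and~$\ol ha_2$.
By Lemma~\ref{lem:Avoid}(2), a substitution~$b_2\mapsto b_2+r\ol ha_2$ moves~$b_2$ out of all of them.

\smallskip
Lemma~\ref{lem:Partner} now applies to~$v'$ and produces the required~$w$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:Cancellation}}

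\begin{proof}[Proof of Theorem~\ref{thm:Cancellation}]
By induction, it suffices to treat the case~$n=1$.
Write~$M'=M_0\oplus\HH_1$, so that~$\Phi$ is an isometry from~$M\oplus\HH$ to~$W=M'\oplus\HH_2$.
We are free to compose~$\Phi$ with elements of~$\Gamma$.
Our aim is to arrange that~$\Phi(e)=e_2$ and~$\Phi(f)=f_2$, since~$\Phi$ then restricts to the required isometry between the orthogonal complements~$M$ and~$M'$.

The vector~$v:=\Phi(e)\in W^\circ$ is isotropic, and it is unimodular because~$\mu(v,\Phi(f))=1$.
By Proposition~\ref{prop:Partner}, we may assume that there is an isotropic~$w\in\HH_1\oplus\HH_2$ with~$\mu(w,v)=1$.
Let~$v'$ be the component of~$v$ in~$\HH_1\oplus\HH_2$.
Then~$w':=v'-q(v')w$ is isotropic and~$\mu(w,w')=1$, so~$w$ and~$w'$ span a copy of~$\HH$.
The pairing~$\mu$ is $\La$-valued on~$\HH_1\oplus\HH_2$ and has invertible Gram matrix on this copy, which is therefore an orthogonal summand.
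Its complement~$P$ has rank~$2$ and satisfies~$A(P)=0=Q(P)$, so~$P\cong\HH$ by Theorem~\ref{thm:Base}.
Thus some isometry of~$\HH_1\oplus\HH_2$ sends~$w$ to~$e_2$, and we may assume that~$\mu(e_2,v)=1$.

Lemma~\ref{lem:Clear} now moves~$v$ to~$f_2$, and~$J_2^{-1}$ moves~$f_2$ to~$e_2$.
At this point~$\Phi(e)=e_2$, so the isotropic vector~$\Phi(f)\in W^\circ$ satisfies~$\mu(e_2,\Phi(f))=1$.
A second application of Lemma~\ref{lem:Clear} arranges that~$\Phi(f)=f_2$ as well.
\end{proof}

\section{Nonsingular forms}\label{sec:Nonsingular}

This section proves Theorems~\ref{thm:Nonsingular} and~\ref{thm:Split}.
Note that~$Q(M)=M/xM$ when~$M$ is nonsingular.

\subsection{The indefinite case}
The idea is to pass to a sublattice to which Theorem~\ref{thm:Classification} applies.

\begin{proof}[Proof of Theorem~\ref{thm:Nonsingular}(1)]
The only units of~$\La$ fixed by the involution are~$\pm1$, which settles the case of rank at most~$1$.
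Assume that~$Q:=Q(M)$ is indefinite of rank~$n$.
An indefinite unimodular form contains a primitive isotropic vector~$\epsilon$, and~$Q_0:=\epsilon^\perp/\Z\epsilon$ is unimodular.
Choose a basis~$m_1,\dots,m_n$ of~$M$ such that~$m_1$ reduces to~$\epsilon$ and~$m_1,\dots,m_{n-1}$ reduce to a basis of~$\epsilon^\perp$.
Consider the sublattice
\[
M_1:=\langle m_1,\dots,m_{n-1},xm_n\rangle=\{m\in M:\lambda(m,m_1)\in x\La\}.
\]
It is the dual lattice of~$\langle x^{-1}m_1,m_2,\dots,m_n\rangle$.
Hence~$M_1^\#/M_1\cong(\La/x)^2$, so~$M_1$ is admissible with~$A(M_1)=0$.
Evaluating its Gram matrix at~$t=1$ shows that~$Q(M_1)\cong Q_0$.
Theorem~\ref{thm:Classification} gives
\[
M_1\cong(Q_0\otimes\La)\oplus\HH .
\]
The first summand is nonsingular and therefore also splits off~$M$.
Thus~$M\cong(Q_0\otimes\La)\oplus P$, where~$P\supset\HH$ and~$P/\HH\cong\La/x$.
It remains to show that~$P$ is extended.

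The infinite cyclic subgroup~$xP/x\HH$ of~$\HH/x\HH=\Z^2$ is generated by some~$ae+bf$ with~$a,b\in\Z$.
These integers are coprime because~$\HH/xP\subset P/xP$ is torsion-free.
The isometries of~$\HH$ from Construction~\ref{cons:Moves} allow us to replace~$(a,b)$ by~$(a\pm2b,b)$, by~$(a,b\pm2a)$, or by~$(-b,a)$.
The first two moves reduce~$|a|+|b|$ unless~$ab=0$ or~$|a|=|b|$, so we may assume that~$a=1$.
Then~$x^{-1}(e+bf)$ and~$f$ form a basis of~$P$, with the integral Gram matrix~$\bsm -b&1\\1&0\esm$.
\end{proof}

\subsection{The definite case}
The forms below are neighbours of~$Q\otimes\La$ in the sense of Kneser~\cite{Kneser}.
We tell them apart using the integer-valued form given by the constant coefficient of~$\lambda$; compare~\cite{FHMT}.

\begin{proof}[Proof of Theorem~\ref{thm:Nonsingular}(2)]
We may assume that~$Q$ is positive definite.
We write~$Q$ for the lattice, for its pairing, and for the hermitian extension of this pairing.
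The form~$Q$ is isotropic modulo~$5$.
Indeed, this holds for every form of rank at least~$3$, and in rank~$2$ it holds because~$-\det Q=-1$ is a square modulo~$5$.
By Hensel's lemma, there is a primitive~$z\in Q$ with~$Q(z,z)\equiv0\bmod 25$.
Choose~$y\in Q$ with~$Q(y,z)=1$ and set~$z':=z-Q(z,z)y$.
Then~$Q(z',z)=0$ and~$z'\equiv z\bmod25$.

For~$k\geq1$, set~$p:=\sum_{i=1}^k(t^{5^i}-t^{-5^i})$ and define
\[
B(m):=m+\tfrac15\,p\,Q(m,z)z',\qquad \lambda_k(m,n):=Q(Bm,Bn)\qquad(m,n\in Q\otimes\La).
\]
Since~$\ol p=-p$, we have
\begin{multline*}
\lambda_k(m,n)=Q(m,n)+\frac p5\bigl(Q(m,z)Q(z',n)-Q(m,z')Q(z,n)\bigr)\\
-\frac{p^2}{25}\,Q(z',z')Q(m,z)Q(z,n).
\end{multline*}
This lies in~$\La$ because~$z'\equiv z\bmod25$.
Moreover~$\det B=1$ and~$p(1)=0$.
Thus~$M_k:=(Q\otimes\La,\lambda_k)$ is nonsingular and~$Q(M_k)=Q$.

Let~$\nu(M)$ be the least~$C$ such that~$M$ is generated by vectors~$m$ for which the constant coefficient of~$\lambda(m,m)$ is at most~$C$.
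This number is finite, and it is invariant under isometries and under~$t\mapsto t^{-1}$.
It suffices to show that~$\nu(M_k)\geq 2k/75$.

Every generating set of~$M_k$ contains a vector~$m$ for which~$s:=Q(m,z)$ is not in~$5\La$.
Write~$Bm=\sum_j\xi_jt^j$ with~$\xi_j\in\frac15Q$.
The constant coefficient of~$\lambda_k(m,m)$ is~$\sum_jQ(\xi_j,\xi_j)$, and each nonzero~$\xi_j$ contributes at least~$1/25$.
We have~$Q(Bm,z)=s$ and~$5Bm\equiv psz'\bmod5$.
Hence~$\xi_j\neq0$ whenever the $j$-th coefficient of~$s$ or of~$ps$ is nonzero modulo~$5$.

Suppose that~$s$ has~$w\geq1$ nonzero coefficients modulo~$5$.
Base~$5$ expansions with digits in~$\{-2,\dots,2\}$ are unique, so two distinct translates of the set~$\{\pm5^i:1\leq i\leq k\}$ have at most two common elements.
Consequently~$ps$ has at least~$2k-2(w-1)$ nonzero coefficients modulo~$5$.
The number of nonzero~$\xi_j$ is therefore at least~$\max(w,2k-2w+2)\geq2k/3$, as required.
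\end{proof}

\begin{remark}
Here is a small explicit example, which gives a knotted $\Z$-sphere in~$\mathbb{CP}^2\#\mathbb{CP}^2$.
Set~$\alpha:=t^3-t+1$ and
\[
B:=\begin{pmatrix}\alpha&2t+2\\ t^3\ol\alpha&2t\end{pmatrix}.
\]
Since~$\det B=-2$, half the pullback by~$B$ of the standard form on~$\La^2$ has determinant~$1$.
It is $\La$-valued, and it is positive definite at~$t=1$.
If it were extended, it would represent~$1$, and so some vector~$Bm$ would have exactly two odd coefficients.
But modulo~$2$, the vector~$Bm$ is a multiple of~$(\alpha,t^3\ol\alpha)^T$, so it has either no odd coefficients or at least four.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:Split}}
The smooth definite case appears in~\cite{KawDef}, and the use of finite covers goes back to~\cite{FHMT}.
We include a short argument for completeness.

\begin{proof}[Proof of Theorem~\ref{thm:Split}]
A closed oriented $4$-manifold~$Y$ with fundamental group~$\Z$ has a nonsingular equivariant intersection form~$M$.
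If~$M$ is extended, then~$Y$ splits off~$S^1\times S^3$ by the classification in~\cite[Theorem~10.7A]{FQ}; see~\cite{HT}.
Theorem~\ref{thm:Nonsingular}(1) therefore settles the indefinite case.

Assume that~$Y$ is smooth and, without loss of generality, positive definite.
A Gram matrix~$G(t)$ of~$M$ is invertible on the unit circle and positive definite at~$t=1$.
Hence, for some~$\eta>0$, all eigenvalues of~$G(\omega)$ with~$|\omega|=1$ are at least~$\eta$.
The intersection form of the $k$-fold cover of~$Y$ is the lattice~$L_k:=M/(t^k-1)M$, equipped with the constant coefficient of~$\lambda\bmod(t^k-1)$~\cite[Lemma~2.2]{FHMT}.
It is positive definite, so it is diagonalisable by Donaldson's theorem~\cite{Donaldson}.

Suppose that~$M\neq0$ and choose~$\xi\in L_k$ of norm~$1$.
By Parseval's identity, $\xi$ has at most~$1/\eta$ nonzero coefficients.
Let~$d$ bound the absolute values of the exponents in~$G(t)$.
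For large~$k$, some~$d$ consecutive exponents modulo~$k$ do not occur in~$\xi$.
We can then lift~$\xi$ to a vector~$m\in M$ whose exponents lie among~$k-d$ consecutive integers.
All exponents of~$\lambda(m,m)$ are less than~$k$ in absolute value, so its constant coefficient is~$1$.
As~$\lambda(m,m)$ is nonnegative on the unit circle, its other coefficients have absolute value less than~$1$, and so~$\lambda(m,m)=1$.
Thus~$M$ splits off~$\langle1\rangle$.
The lattices associated with the complement are orthogonal summands of the~$L_k$, so they are again diagonalisable.
By induction on the rank, $M$ is extended.

For the last assertion, Theorem~\ref{thm:Closed} leaves only the case of a smooth $\Z$-sphere~$S\subset X$.
Surgery on~$S$ yields a smooth closed $4$-manifold with fundamental group~$\Z$ and form~$M_S$.
Hence~$M_S$ is extended, and~$S$ is unknotted as in Section~\ref{sub:Outline}.
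\end{proof}

\appendix
\section{Prime avoidance in~$\Z[t^{\pm1}]$}\label{sec:Avoid}

The first part of the following lemma is standard.
The second is the variant that is needed when the parameter must be fixed by the involution.

\begin{lemma}\label{lem:Avoid}
Let~$\mathcal P$ be a finite set of prime ideals of~$\La$, and let~$b\in\La$.
\begin{enumerate}
\item If~$\mathfrak c$ is an ideal such that no member of~$\mathcal P$ contains~$(b)+\mathfrak c$, then some element of~$b+\mathfrak c$ lies in no member of~$\mathcal P$.
\item If~$a\in\La$ and no member of~$\mathcal P$ contains both~$a$ and~$b$, then some element of~$b+Ra$ lies in no member of~$\mathcal P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every prime ideal of~$\La$ is an intersection of maximal ideals.
We can therefore enlarge each member of~$\mathcal P$ to a maximal ideal without losing the hypothesis.

For~(1), the members of~$\mathcal P$ that contain~$\mathfrak c$ do not contain~$b$, and so they impose no condition.
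By the Chinese remainder theorem, $\mathfrak c$ surjects onto the product of the residue fields of the other members.

For~(2), given~$\mathfrak n\in\mathcal P$, the ideal~$\mathfrak m:=\mathfrak n\cap R$ is maximal in~$R$.
The set of~$r\in R$ with~$b+ra\in\mathfrak n$ is either empty or a single residue class modulo~$\mathfrak m$.
The ring
\[
\La/\mathfrak m\La\cong(R/\mathfrak m)[T]/(T^2-(2-u)T+1)
\]
has at most two maximal ideals.
It has only one if~$R/\mathfrak m=\F_2$, since the quadratic is then~$(T+1)^2$ or~$T^2+T+1$.
In every case, some residue class modulo~$\mathfrak m$ is not excluded.
The Chinese remainder theorem in~$R$ concludes the proof.
\end{proof}

\begin{thebibliography}{FHMT07}

\bibitem[Bas73]{Bass}
H.~Bass, \emph{Unitary algebraic $K$-theory}, in: Algebraic $K$-theory III, Lecture Notes in Math.~343, Springer, 1973, 57--265.

\bibitem[BS16]{BS}
R.~\.{I}.~Baykur and N.~Sunukjian, \emph{Knotted surfaces in $4$-manifolds and stabilizations}, J.~Topol.~9 (2016), 215--231.

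\bibitem[Con26]{Conway}
A.~Conway, \emph{Unknotting orientable surfaces}, arXiv preprint, September 2026.

\bibitem[CPP22]{CPP}
A.~Conway, L.~Piccirillo and M.~Powell, \emph{$4$-manifolds with boundary and fundamental group~$\Z$}, arXiv:2205.12774.

\bibitem[CP23]{CP}
A.~Conway and M.~Powell, \emph{Embedded surfaces with infinite cyclic knot group}, Geom.\ Topol.~27 (2023), 739--821.

\bibitem[Don87]{Donaldson}
S.~K.~Donaldson, \emph{The orientation of Yang--Mills moduli spaces and $4$-manifold topology}, J.~Differential Geom.~26 (1987), 397--428.

\bibitem[Dur77]{Durfee}
A.~H.~Durfee, \emph{Bilinear and quadratic forms on torsion modules}, Adv.\ Math.~25 (1977), 133--164.

\bibitem[FQ90]{FQ}
M.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[FHMT07]{FHMT}
S.~Friedl, I.~Hambleton, P.~Melvin and P.~Teichner, \emph{Non-smoothable four-manifolds with infinite cyclic fundamental group}, Int.\ Math.\ Res.\ Not.\ (2007), arXiv:math/0611077.

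\bibitem[HT97]{HT}
I.~Hambleton and P.~Teichner, \emph{A non-extended hermitian form over~$\Z[\Z]$}, Manuscripta Math.~93 (1997), 435--442.

\bibitem[Kaw13]{KawIndef}
A.~Kawauchi, \emph{Splitting a $4$-manifold with infinite cyclic fundamental group, revised}, J.~Knot Theory Ramifications~22 (2013).

\bibitem[Kaw14]{KawDef}
A.~Kawauchi, \emph{Splitting a $4$-manifold with infinite cyclic fundamental group, revised in a definite case}, J.~Knot Theory Ramifications~23 (2014).

\bibitem[Kne57]{Kneser}
M.~Kneser, \emph{Klassenzahlen definiter quadratischer Formen}, Arch.\ Math.~8 (1957), 241--250.

\bibitem[Lam06]{Lam}
T.~Y.~Lam, \emph{Serre's problem on projective modules}, Springer, 2006.

\bibitem[OP22]{OP}
P.~Orson and M.~Powell, \emph{Mapping class groups of simply connected $4$-manifolds with boundary}, arXiv:2207.05986.

\bibitem[Sun15]{Sunukjian}
N.~Sunukjian, \emph{Surfaces in $4$-manifolds: concordance, isotopy, and surgery}, Int.\ Math.\ Res.\ Not.\ (2015), 7950--7978.

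\end{thebibliography}

\end{document}
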